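# Blackadar's lifting problem and the range of the invariant for finite group actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blackadar asked whether every automorphism of order $n$ of the scaled dimension group of an AF algebra lifts to an automorphism of order $n$. We show that the answer is no for every $n\ge2$, and that it is yes for all simple AF algebras. More generally, finite order automorphisms of the Elliott invariant lift, with the same order, for all unital classifiable C\*-algebras. This follows from a realization theorem for arbitrary finite groups: every equivariant $KK$-class of a unital nuclear UCT algebra, with any trace simplex and any equivariant pairing, comes from a strongly outer action on a stably finite classifiable algebra. We also answer Katsura's lifting problem for Kirchberg algebras in the negative.

## 1. Introduction

A classification of group actions has two halves: the invariant should determine the action, and one should know which invariants occur. Gardella and Santiago [GS] introduced the equivariant Cuntz semigroup and used it to classify locally representable actions of finite abelian groups on certain stably finite algebras. The first half has since been carried much further, by Gabe and Szabó [GSz] for Kirchberg algebras and by Gardella [Ga] for strongly outer actions in the stably finite case. The most basic question in the second half has remained open.

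> **Blackadar's problem** [Bl, 10.11.3]. Let $A$ be an AF algebra and $\sigma$ an automorphism of order $n$ of its scaled ordered $K_0$-group. Is $\sigma$ induced by an automorphism of $A$ of order $n$?

Call a C\*-algebra *classifiable* if it is unital, separable, simple, nuclear and $\mathcal Z$-stable, and satisfies the UCT. Its Elliott invariant is
$$\mathrm{Ell}(A)=\big(K_0(A),\,[1],\,K_1(A),\,T(A),\ \rho_A\colon K_0(A)\to\operatorname{Aff}T(A)\big).$$
The lifting question for group actions on invariants of classifiable algebras is posed in [CGSTW, Question 9.12] and [STW, Problem LII].

**Previous results.**

- For UCT Kirchberg algebras, Katsura [Kat] proved that actions on $K$-theory lift when the group is finite with cyclic Sylow subgroups. This extended [BKP] and [Sp]. He asked whether they lift for all groups.
- For stably finite classifiable algebras, actions of a finite group $G$ were known to lift when $A$ absorbs the UHF algebra $M_{|G|^\infty}$, by Barlak–Szabó [BS] and [CGSTW, §9]. Those lifts have the Rokhlin property, which is often obstructed without UHF absorption.
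- Zhang [Zh1, Zh2] lifted certain split involutions of simple dimension groups.

**New results.** Blackadar's problem has a negative answer, even if the lift is allowed to have a larger finite order.

**Theorem A.** *For every $n\ge2$ there are a unital AF algebra $A$ with finitely many ideals and an automorphism of order $n$ of $(K_0(A),K_0(A)^+,[1])$ that is not induced by any automorphism of $A$ of finite order.*

For $n=2$ the algebra has 15 primitive ideals, and the obstruction is that the Fano plane is not representable in characteristic zero. For simple algebras the answer is positive.

**Theorem B.** *Let $G$ be a finite group and $A$ a classifiable C\*-algebra.*

1. *An action of $G$ on $\mathrm{Ell}(A)$ lifts to $A$ if and only if the underlying action on $(K_0(A),[1],K_1(A))$ lifts to the Kirchberg algebra $A\otimes\mathcal O_\infty$.*
2. *If the Sylow subgroups of $G$ are cyclic, for instance if $G=\mathbb Z/n$, then every action of $G$ on $\mathrm{Ell}(A)$ lifts to $A$. Likewise, every action of such a group on the scaled dimension group of a simple AF algebra, unital or not, lifts.*

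So positivity and traces never obstruct lifting for classifiable algebras. This comes from the next theorem. For finite groups it determines the range of the $KK^G$-classes, trace simplices and pairings that underlie the classification in [Ga].

**Theorem C.** *Let $G$ be a finite group. Let $X$ be a unital separable nuclear $G$-algebra satisfying the ordinary UCT. Let $\Delta$ be a nonempty metrizable Choquet simplex with an affine $G$-action, and let $\rho\colon K_0(X)\to\operatorname{Aff}\Delta$ be an equivariant homomorphism with $\rho[1]=1$. Then there exist*

- *a classifiable algebra $A$ with a strongly outer $G$-action,*
- *a $KK^G$-equivalence $\kappa\colon X\to A$ with $\kappa_*[1]=[1]$ in $K_0^G(A)$, and*
- *an equivariant affine homeomorphism $T(A)\cong\Delta$ under which $\rho_A\circ\kappa_*=\rho$.*

Some hypothesis on $G$ is needed in Theorem B(2). Let $\mathfrak h\cong\mathbb Z^4$ be the ring of Hurwitz quaternions, with $Q_8=\{\pm1,\pm i,\pm j,\pm k\}$ acting by left multiplication.

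**Theorem D.** *There is no $Q_8$-algebra $B$ with $K_1(B)=0$ such that $K_0(B)$ is isomorphic to $\mathfrak h$ or to $\mathbb Q\oplus\mathfrak h$ as a $Q_8$-module.*

Hence Katsura's lifting problem has a negative answer, as does his question whether $\operatorname{Aut}(A)\to\operatorname{Aut}(K_*(A))$ always splits: take the Kirchberg algebra with invariant $(\mathbb Z^4,0,0)$. Lifting also fails for a simple AF algebra with a unique trace: order $\mathbb Q\oplus\mathfrak h$ strictly by the first coordinate, with unit $(1,0)$.

Our positive results concern finite groups and the Elliott invariant, not the total invariant of [CGSTW]. We do not determine the full list of finite groups for which all actions lift.

## 2. Conventions and quoted results

Algebras are separable, apart from multiplier algebras and products. Groups are finite. We write $SB$ for the suspension, $B^+$ for the unitization, and $K^G_*(B)=K_*(B\rtimes G)$, which is a module over the representation ring $R(G)$. Restriction $K_*^G(B)\to K_*(B)$ and induction satisfy $\mathrm{res}\circ\mathrm{ind}=\sum_g g$ and $\mathrm{ind}\circ\mathrm{res}=[\ell^2G]$.

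An action is *strongly outer* if no $g\neq1$ becomes inner in the GNS closure of a $g$-invariant tracial state.

We use the Künneth theorem and the theory of AF algebras and dimension groups ([Bl], [EHS]) freely, together with the following results.

**(F1) Classification** (see [CGSTW] and the history there). Every isomorphism between the Elliott invariants of two classifiable algebras is induced by a \*-isomorphism.

**(F2)** [Kat]. If $G$ has cyclic Sylow subgroups and $X$ is a unital UCT Kirchberg algebra, then every action of $G$ on $(K_0(X),[1],K_1(X))$ lifts to $X$.

**(F3)** ([Ka2], [MN, §2]). The category $KK^G$ is triangulated. Equivariantly semisplit extensions give exact triangles, and every class in $KK_1^G$ comes from such an extension after stabilizing the ideal. Extensions with nuclear quotient are equivariantly semisplit. The limit of a sequence of nuclear $G$-algebras is its homotopy colimit, so it has Milnor $\varprojlim^1$-sequences. For the last two statements, the required completely positive maps are made equivariant by averaging over $G$.

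**(F4)** [Ka1, Theorem 6]. Let $F$ be unital and nuclear. Let $\pi_0$ be a faithful unital representation of $F$ of infinite multiplicity on a separable Hilbert space $H_0$, and regard it as acting on $H_0\otimes E$. For every unital representation $\psi$ of $F$ on a countably generated Hilbert $E$-module, $\psi\oplus\pi_0$ is unitarily equivalent to $\pi_0$ modulo compact operators.

## 3. Equivariant K-theory with divisible torsion coefficients

Let $\Gamma$ be cyclic of order $m$ with a faithful character $\omega$, so that $R(\Gamma)=\mathbb Z[\omega]/(\omega^m-1)$. We write $N^\Gamma$ and $N_\Gamma$ for invariants and coinvariants.

**Lemma 3.1.** *Let $Y$ be a $\Gamma$-algebra with $K_1(Y)=0$, and put $N=K_0(Y)$. There is a cyclic six-term exact sequence, natural in $Y$,*
$$K_0^\Gamma(Y)\xrightarrow{1-\omega}K_0^\Gamma(Y)\xrightarrow{\mathrm{res}}N^\Gamma\to K_1^\Gamma(Y)\xrightarrow{1-\omega}K_1^\Gamma(Y)\to N_\Gamma\xrightarrow{\delta_\Gamma}K_0^\Gamma(Y).$$
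*For a subgroup $\Lambda$ and $y\in N$ we have $\mathrm{res}^\Gamma_\Lambda\,\delta_\Gamma[y]=\delta_\Lambda\big[\sum_{g\in\Gamma/\Lambda}gy\big]$.*

*Proof.* This is the Gysin sequence. Let $\Gamma$ rotate the closed disc through $\omega$, and consider
$$0\to C_0(\mathbb D,Y)\to C(\overline{\mathbb D},Y)\to C(\mathbb T,Y)\to0.$$
Equivariant Bott periodicity identifies the first map on $K_*^\Gamma$ with $1-\omega$, up to a unit.

The action on $\mathbb T$ is free. So $K_*^\Gamma(C(\mathbb T,Y))$ is the $K$-theory of the fixed point algebra, which is the mapping torus of a generator of $\Gamma$ acting on $Y$. Its $K_0$-group is $N^\Gamma$, via evaluation at a point, and its $K_1$-group is $N_\Gamma$.

The class $[y]\in N_\Gamma$ is obtained by placing the suspension of $y$ on a small oriented arc and extending equivariantly. The $\Gamma$-orbit of this arc splits into $\Lambda$-orbits carrying the classes $gy$, $g\in\Gamma/\Lambda$. Restriction commutes with boundary maps and with the Bott isomorphism, which gives the last formula. ∎

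From now on $m>1$ is a power of a prime $p$. Fix a nuclear UCT algebra $\mathcal P$ with $K_0(\mathcal P)=\mathbb Z/p^\infty$ and $K_1(\mathcal P)=0$, carrying the trivial action. The Künneth theorem gives two facts:

- $K_*^\Gamma(B\otimes\mathcal P)$ is a $p$-primary torsion group for every $\Gamma$-algebra $B$.
- If $K_0(B)$ is torsion free and $K_1(B)=0$, then $K_0(B\otimes\mathcal P)=K_0(B)\otimes\mathbb Z/p^\infty$ and $K_1(B\otimes\mathcal P)=0$.

Since $(1-\omega)^m\in pR(\Gamma)$, the element $1-\omega$ acts locally nilpotently on $K_*^\Gamma(B\otimes\mathcal P)$. Therefore
$$\text{every nonzero submodule of }K_i^\Gamma(B\otimes\mathcal P)\text{ meets }\ker(1-\omega)\text{ nontrivially.}\tag{1}$$

Put $R=R(\Gamma)\otimes\mathbb Z_p$, where $\mathbb Z_p$ denotes the $p$-adic integers. Let $\mathbb F=\mathbb Q_p(\xi)$, with $\xi$ a primitive $m$-th root of unity. The field $\mathbb F$ is an $R$-module via $\omega\mapsto\xi$. It is a direct factor of $R[1/p]$, so $\operatorname{Hom}_R(-,\mathbb F)$ is exact. Define
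$$\mathcal H_i(B)=\operatorname{Hom}_R\Big(\operatorname{Hom}\big(K_i^\Gamma(B\otimes\mathcal P),\mathbb Z/p^\infty\big),\ \mathbb F\Big).$$
These are covariant functors from $\Gamma$-algebras to $\mathbb F$-vector spaces, with natural six-term exact sequences.

**Lemma 3.2.** *Let $B$ be a $\Gamma$-algebra, and let $\Lambda\le\Gamma$ be the subgroup of index $p$.*

1. *If $B$ is the algebra of compact operators on a nonzero Hilbert space, then $\mathcal H_0(B)\cong\mathbb F$.*
2. *If $K_1(B)=0$ and $K_0(B)\cong\mathbb Q\oplus\mathbb Z[\Gamma/\Lambda]$ as $\Gamma$-modules, then $\mathcal H_*(B)=0$.*

*Proof.* (1) Since $\Gamma$ is cyclic, the action is implemented by a unitary representation. So $K_0^\Gamma(B\otimes\mathcal P)\cong R(\Gamma)\otimes\mathbb Z/p^\infty$, whose dual is isomorphic to $R$.

(2) Apply Lemma 3.1 to $Y=B\otimes\mathcal P$, for which $N=(\mathbb Z/p^\infty)[\Gamma/\Lambda]$. By divisibility, the norm map $\mathrm{res}\circ\mathrm{ind}\colon N\to N^\Gamma$ is onto. Hence $1-\omega$ is injective on $K_1^\Gamma(Y)$, and $K_1^\Gamma(Y)=0$ by (1). The same argument gives $K_1^\Lambda(Y)=0$, so $\delta_\Lambda$ is injective.

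The map $N_\Gamma\to N_\Lambda=N$ given by $[y]\mapsto\sum_{g\in\Gamma/\Lambda}gy$ is also injective. Thus $\mathrm{res}^\Gamma_\Lambda$ is injective on $\operatorname{im}\delta_\Gamma=\ker(1-\omega)$. By (1) it is injective on all of $K_0^\Gamma(Y)$.

The character $\omega^{m/p}$ is trivial on $\Lambda$, so $1-\omega^{m/p}$ annihilates $K_0^\Gamma(Y)$. This element acts invertibly on $\mathbb F$, so $\mathcal H_*(B)=0$. ∎

## 4. Proof of Theorem A

It suffices to treat $n=p$ prime. For general $n$, choose a prime $p\mid n$ and add a direct summand $\mathbb C^n$ with the cyclic shift. Any lift preserves both summands.

### A pattern that exists only in characteristic $p$

Consider three disjoint sets
$$\Omega_2=\{0,\dots,p\},\qquad \Omega_1=\{a_0,\dots,a_p,b_0,\dots,b_p,c\},\qquad \Omega_0=\{0',\dots,p',*\}.$$
Let $\varepsilon_0,\dots,\varepsilon_p$ be the standard basis of $\mathbb Z^{\Omega_2}$, and put $\mathbf 1=\sum_l\varepsilon_l$. Define an $\Omega_1\times\Omega_2$ matrix $v$ and an $\Omega_0\times\Omega_1$ matrix $w$ by their rows:
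$$v_{a_l}=\varepsilon_l,\quad v_{b_l}=\mathbf 1-\varepsilon_l,\quad v_c=\mathbf 1;\qquad w_{l'}=a_l+b_l-c,\quad w_*=b_0+\dots+b_p.$$
The rows $l'$ of $wv$ vanish, and the row $*$ equals $p\mathbf 1$. This is a classical configuration from matroid theory (compare [La]). For $p=2$ it is the Fano plane.

**Lemma 4.1.** *Let $\tilde v,\tilde w$ be matrices over a field of characteristic zero whose zero entries are in exactly the same positions as those of $v,w$. Then $\tilde w\tilde v\ne0$.*

*Proof.* Suppose $\tilde w\tilde v=0$. Rescale the columns of $\tilde v$ so that $\tilde v_c=\mathbf 1$. Row $l'$ of the equation puts $\tilde v_{b_l}$ in the span of $\mathbf 1$ and $\varepsilon_l$. Its $l$-th entry vanishes, so it is a nonzero multiple of $\mathbf 1-\varepsilon_l$. Row $*$ now says that the vectors $\mathbf 1-\varepsilon_l$ are linearly dependent. But the matrix with these rows has eigenvalues $p$ and $-1$. ∎

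### The dimension group

Below, $i\in\Omega_2$, $j\in\Omega_1$ and $k\in\Omega_0$. Partially order $\Omega=\{\infty\}\sqcup\Omega_2\sqcup\Omega_1\sqcup\Omega_0$ as follows:

- $\infty$ is the greatest element, and $i>k$ always;
- $i>j$ if and only if $v_{ji}\neq0$;
- $j>k$ if and only if $w_{kj}\ne0$.

With $\zeta=e^{2\pi\sqrt{-1}/p}$, put
$$D_\infty=\mathbb Z,\qquad D_i=\mathbb Q\oplus\bigoplus_{r=0}^{p-2}\mathbb Zx_{i,r},\qquad D_j=\mathbb Ze_j,\qquad D_k=\mathbb Q\oplus\mathbb Z[\zeta]y_k.$$
Give $D_\infty$ and $D_j$ the usual order. A nonzero element of $D_i$ or $D_k$ is positive when its rational coordinate is strictly positive. All of these are simple dimension groups.

Order $D=\bigoplus_{s\in\Omega}D_s$ lexicographically: $d\ge0$ means that $d_s\ge0$ for every $s$ such that $d$ vanishes on $U_s=\{t:t>s\}$. Looking at maximal elements of supports shows that this defines a proper cone. The group is countable, directed and unperforated.

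To check interpolation, let $f^1,f^2\le g^1,g^2$. We choose $d_s$ by downward induction on $s$. If $f^\mu$ and $g^\nu$ both agree with $d$ on $U_s$, then $f^\mu_s\le g^\nu_s$. Since $D_s$ is directed and has interpolation, we can choose $d_s$ above $f^\mu_s$ for every $f^\mu$ agreeing with $d$ on $U_s$, and below $g_s^\nu$ for every such $g^\nu$. Then $f^\mu\le d\le g^\nu$ for all $\mu,\nu$.

By [EHS] there is a unital AF algebra $A$ with $K_0(A)=D$ and unit class $1\in D_\infty$. Its ideals correspond to the down-sets of $\Omega$. Each order-convex subset $C\subseteq\Omega$ gives a subquotient $A_C$ with $K_0(A_C)=\bigoplus_{s\in C}D_s$. If $C$ is an antichain, then $A_C=\bigoplus_{s\in C}A_s$. Each $A_j$ is an algebra of compact operators, because $D_j=\mathbb Z$.

### The automorphism

Let $\sigma$ fix $D_\infty$ and all the copies of $\mathbb Q$, and act as multiplication by $\zeta$ on each $\mathbb Z[\zeta]y_k$. Put
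$$\sigma e_j=e_j+\sum_kw_{kj}y_k,\qquad z_i=\sum_jv_{ji}e_j+\frac p{1-\zeta}\,y_*.$$
Here $p/(1-\zeta)\in\mathbb Z[\zeta]$, and the formula for $wv$ gives $\sigma z_i=z_i$. Finally, put
$$\sigma x_{i,r}=x_{i,r+1}\quad(r<p-2),\qquad \sigma x_{i,p-2}=z_i-\sum_{r=0}^{p-2}x_{i,r}.$$

We have $\sigma^pe_j=e_j$ because $1+\zeta+\dots+\zeta^{p-1}=0$. Also $(1+\sigma+\dots+\sigma^{p-1})x_{i,0}=z_i$ is fixed, so $\sigma^px_{i,0}=x_{i,0}$. Hence $\sigma$ has order $p$.

The map $\sigma$ sends $D_s$ into $\bigoplus_{t\le s}D_t$, and its diagonal blocks are order automorphisms. So it preserves the order, the unit and every order ideal.

If $i>j$, the $K_0$-group of $A_{\{i,j\}}$ is the direct sum of $\mathbb Q$ and the free $\mathbb Z[\sigma]/(\sigma^p-1)$-module on $x_{i,0}$. If $j>k$, the same holds for $A_{\{j,k\}}$, with generator $e_j$. Both statements use that the nonzero entries of $v$ and $w$ are $\pm1$.

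### There is no lift of finite order

Suppose an automorphism $\alpha$ of finite order induces $\sigma$. Replace $\alpha$ by a power whose exponent is $1$ modulo $p$ and is divisible by the prime-to-$p$ part of the order. Then $\Gamma=\langle\alpha\rangle$ is a nontrivial cyclic $p$-group, and $\alpha$ still induces $\sigma$. Every ideal of $A$ is invariant, so we have boundary maps
$$\bigoplus_i\mathcal H_1(A_i)\xrightarrow{\ \tilde v\ }\bigoplus_j\mathcal H_0(A_j)\xrightarrow{\ \tilde w\ }\bigoplus_k\mathcal H_1(A_k).$$
The first factors through $\mathcal H_0(A_{\Omega_1\cup\Omega_0})$, so $\tilde w\tilde v=0$.

By naturality, the entry $\tilde v_{ji}$ is the boundary map of
$$0\to A_j\to A_{\{i,j\}}\to A_i\to0.$$
If $v_{ji}=0$, this extension is a direct sum and $\tilde v_{ji}=0$. Otherwise $\mathcal H_*(A_{\{i,j\}})=0$ by Lemma 3.2(2), and $\tilde v_{ji}$ is an isomorphism. In the same way, $\tilde w_{kj}$ is zero if $w_{kj}=0$ and is an isomorphism otherwise.

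By Lemma 3.2(1), each $\mathcal H_0(A_j)$ is one-dimensional. Every $i$ and every $k$ is comparable to some $j$, so all the summands above are one-dimensional. Thus $\tilde v$ and $\tilde w$ are matrices over $\mathbb F$ that contradict Lemma 4.1. ∎

## 5. Proof of Theorem D

Suppose $B$ exists. Take $p=2$, let $\Gamma=\{\pm1\}$ be the centre of $Q_8$, and put $Y=B\otimes\mathcal P$. Then $N=\mathfrak h\otimes\mathbb Z/2^\infty$, on which the generator of $\Gamma$ acts as $-1$. So $N_\Gamma=0$ and $N^\Gamma\cong\mathfrak h/2\mathfrak h$.

By Lemma 3.1 and (1), $K_0^\Gamma(Y)=0$. With $L=K_1^\Gamma(Y)$, we are left with an exact sequence
$$0\to\mathfrak h/2\mathfrak h\to L\xrightarrow{1-\omega}L\to0.$$
It is $Q_8$-equivariant, since $Q_8$ acts on $Y$ by $\Gamma$-automorphisms.

The map $1+\omega=\mathrm{ind}\circ\mathrm{res}$ vanishes on $L$, because $K_1(Y)=0$. Hence $1-\omega$ is multiplication by $2$, and $L\cong(\mathbb Z/2^\infty)^4$. Moreover, $-1\in Q_8$ acts on $Y\rtimes\Gamma$ by conjugation with a unitary multiplier, so it acts trivially on $L$.

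Now pass to the $4$-torsion subgroup of $L$. It shows that *the operators $i,j$ on $\mathfrak h/2\mathfrak h$ lift to commuting involutions of $(\mathbb Z/4)^4$*. We prove that this is impossible.

The ideal $\mathfrak m=(1+i)\mathfrak h$ is two-sided, with $\mathfrak m^2=2\mathfrak h$ and $\mathfrak h/\mathfrak m\cong\mathbb F_4$. We have $1+j=(1+i)u$, where $u=(1-i+j-k)/2$ satisfies $u^2-u+1=0$. Identify $\mathfrak h/\mathfrak m$ with $\mathfrak m/2\mathfrak h$ through left multiplication by $1+i$. In $2\times2$ blocks over $\mathbb F_2$, the operators become
$$i=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad j=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad\text{where } u^2+u=1\text{ and }\operatorname{tr}u=1.$$
Their lifts modulo $4$ have the form
$$I=\begin{pmatrix}1+2a&U\\2c&1+2d\end{pmatrix},\qquad J=\begin{pmatrix}1+2a'&V\\2c'&1+2d'\end{pmatrix},\qquad U\equiv1,\ \ V\equiv u\pmod 2.$$
The upper right blocks of the equations $I^2=1$, $J^2=1$ and $IJ=JI$ give, over $\mathbb F_2$,
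$$d=1+a,\qquad u+a'u+ud'=0,\qquad au+d'=a'+ud.$$
Eliminate $d$ and $d'$, and put $b=a'+ua$. The result is $bu+ub=u+u^2=1$. Multiplying by $u$ and taking traces gives $0=\operatorname{tr}u=1$, a contradiction. ∎

## 6. Proof of Theorem C

We first realize the traces on an AF algebra $F$. We then realize the $KK^G$-class of $X$ by an extension of $F$. Finally, we write this extension as an inductive limit and deform the connecting maps to make the limit simple. The building blocks are equivariant variants of those of Elliott and Thomsen [El].

### Step 1. An AF algebra carrying the traces

Choose a countable dense $G$-invariant $\mathbb Q$-subspace $D\subseteq\operatorname{Aff}\Delta$ containing the image of $\rho$. With the strict order and unit $1$, it is a simple dimension group with state space $\Delta$. We realize the action on $D$ by a finite-dimensional version of the model in [BS].

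Write $D=\varinjlim K_0(C_n)$, with $C_n$ finite-dimensional and with unital positive maps $i_n\colon K_0(C_n)\to D$. After passing to a subsequence, there are unital homomorphisms $\theta_{n,g}\colon C_n\to C_{n+1}$, for $g\in G$, such that
$$i_{n+1}(\theta_{n,g})_*=g\,i_n,\qquad (\theta_{n,g})_*(\ker i_n)=0.$$
Put $F_n=C(G,\,C_n\otimes M_{|G|}^{\otimes n})$, with the left translation action. Define equivariant connecting maps by
$$f\longmapsto\Big(g\mapsto\operatorname{diag}_{k\in G}\,(\theta_{n,k}\otimes\mathrm{id})(f(gk))\Big),$$
and let $F$ be the limit. Define $\lambda_n\colon K_0(F_n)\to D$ by
$$\lambda_n\big((x_g)_g\big)=|G|^{-n-1}\sum_gg\,i_n(x_g).$$

If $x'$ is the image of $x$ at the next stage, then $i_{n+1}(x'_g)=|G|^{n+1}g^{-1}\lambda_n(x)$. So the maps $\lambda_n$ are compatible, and $\ker\lambda_n$ dies after two steps. They are unital, positive and equivariant, and the images of the positive cones exhaust $D^+$. Thus $K_0(F)\cong D$ and $T(F)\cong\Delta$ equivariantly. In particular, $F$ is simple and infinite-dimensional.

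Replace each $F_n$ by its image in $F$. The group $G$ permutes the simple summands of $F_n$ freely. Hence restriction $K_0^G(F)\to K_0(F)$ is injective.

### Step 2. An exact triangle

By the UCT, some $j_0\in KK(X,F)$ induces $\rho/|G|$ on $K_0$. Let $j\in KK^G(X,F)$ be the composite
$$X\longrightarrow C(G,X)\xrightarrow{\ \mathrm{id}\otimes j_0\ }C(G,F)\longrightarrow\operatorname{End}(\ell^2G)\otimes F\ \simeq\ F.$$
The middle algebras carry the translation action. The outer maps are $x\mapsto(g^{-1}x)_g$ and $f\mapsto\operatorname{diag}_g(gf(g))$. On $K_0$, the class $j$ induces $\sum_gg(j_0)_*g^{-1}=\rho$. By Step 1, $j_*[1_X]=[1_F]$ in $K_0^G(F)$.

By (F3), $j$ is the class of an extension of $SX$ by a stabilization of $F$. Its middle term $Y$ is nuclear and is a cone of $j$.

We make the cone residually finite-dimensional by a device from [Da]. The algebra $SY$ is quasidiagonal [Vo]. Choose completely positive contractions $\psi_k\colon SY\to M_{d_k}$ that are asymptotically multiplicative and asymptotically isometric. The equivariant maps $y\mapsto(\psi_k(g^{-1}y))_g$ define an extension
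$$0\to I\to M\to SY\to0,\qquad I=\bigoplus_kC(G,M_{d_k}),\quad M\subseteq\prod_kC(G,M_{d_k}).$$
The algebra $E=\{f\in C_0((0,1],M):f(1)\in I\}$ is nuclear and residually finite-dimensional. It maps onto $S^2Y$ with equivariantly contractible kernel, so $E\cong Y$ in $KK^G$. We obtain an exact triangle
$$SE\to X\xrightarrow{\ j\ }F\xrightarrow{\ c\ }E.\tag{2}$$

### Step 3. A unital extension equivalent to $X$

Fix a faithful unital covariant representation $\pi_0$ of $F$ of infinite multiplicity on a separable space $H_0$. Put $H=\ell^2G\otimes H_0$, $\pi=1\otimes\pi_0$ and $J=\mathcal K(H)\otimes E$. We regard $\pi$ as a map into the multiplier algebra $\mathcal M(J)$. The fixed point algebra $J^G\cong\mathcal K\otimes(E\rtimes G)$ is stable, and $K_*(J^G)=K_*^G(E)$.

**Lemma 6.1.** *The class $c$ is represented by a Cuntz pair $(\varphi,\pi)$, where $\varphi\colon F\to\mathcal M(J)$ is unital and equivariant and $\varphi(b)-\pi(b)\in J$ for all $b\in F$.*

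*Proof.* Consider unital equivariant representations of $F$ on countably generated Hilbert $G$-$E$-modules. Write $\psi_1\approx\psi_2$ if an invariant unitary intertwines them modulo compacts. Such a unitary defines a class in $KK^G(F,E)$. Classes of essentially unitary intertwiners add under composition.

We claim that $\psi\oplus\pi\approx\pi$ for every $\psi$, through a unitary of class zero. By (F4), some unitary $W$ intertwines $\psi^\infty\oplus\pi_0$ and $\pi_0$ modulo compacts. The invariant unitary $\operatorname{diag}_g(gWg^{-1})$ shows that $\psi'\oplus\pi\approx\pi$, where $\psi'=1_{\ell^2G}\otimes\psi^\infty$. Let $d$ be its class. Since $\ell^2G$ contains the trivial representation, $\psi\oplus\psi'\cong\psi'$ exactly. The chain
$$\psi\oplus\pi\approx\psi\oplus\psi'\oplus\pi\cong\psi'\oplus\pi\approx\pi$$
has class $-d+0+d=0$. This proves the claim.

Represent $c$ by a cycle $(\psi_+,\psi_-,U)$ with $\psi_\pm$ unital and $U$ invariant. Add the degenerate cycle $(\pi,\pi,1)$ and apply the claim. We may then assume $\psi_\pm=\pi$ and $U\in\mathcal M(J)^G$.

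The index of $U$ in $K_0(J^G)$ is $c_*[1_F]=c_*j_*[1_X]=0$. So, after adding finitely many copies of $(\pi,\pi,1)$ and using $\pi\oplus\pi\cong\pi$, the image of $U$ modulo $J^G$ lifts to an invariant unitary. Replace $U$ by this unitary and put $\varphi=U^*\pi(\cdot)U$. ∎

For such a $\varphi$, define the unital $G$-algebra
$$B(\varphi)=\{(b,f)\in F\oplus C([0,1],\mathcal M(J)):\ f(0)=\varphi(b),\ f(1)=\pi(b),\ f(t)-\pi(b)\in J\ \text{for all }t\}.$$
It is an extension $0\to SJ\to B(\varphi)\xrightarrow{q}F\to0$ of class $\pm c$. To see this, push the extension forward along $J\to J+\pi(F)$, which is split injective in $KK^G$. The result is the mapping torus of the pair $\varphi,\pi$, whose class is $\pm([\varphi]-[\pi])$.

Comparing with (2) gives a $KK^G$-equivalence $\kappa_0\colon X\to B(\varphi)$ with $[q]\circ\kappa_0=j$.

Next we correct the unit. Let $w\in1+J^G$ be a unitary. Choose a path of unitaries $z_t\in1+M_2(J^G)$ from $w^*\oplus w$ to $1$. The homomorphism
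$$B(\operatorname{Ad}w\circ\varphi)\to M_2(B(\varphi)),\qquad(b,f)\mapsto\big(b\oplus0,\ z(f\oplus0)z^*\big),$$
is the corner embedding on the quotient. On the ideal it is unitarily equivalent to the corner embedding. So it is a $KK^G$-equivalence compatible with the maps $q$.

This map sends the class of the unit to $[1]\pm[w]$. Here $[w]$ is mapped into $K_0^G(B(\varphi))$ through $K_1(J^G)\cong K_0(SJ^G)$; the loop $z(1\oplus0)z^*$ is the usual formula for this isomorphism.

The difference $(\kappa_0)_*[1_X]-[1]$ lies in $\ker q_*$. Since $J^G$ is stable, it is the image of some $[w]$. After conjugating $\varphi$, we may therefore assume
$$[q]\circ\kappa_0=j,\qquad(\kappa_0)_*[1_X]=[1]\ \text{ in }K_0^G(B(\varphi)).\tag{3}$$
By the same argument, such a $\kappa_0$ still exists after a further conjugation by a unitary $w\in1+J^G$ with $\|w-1\|<1$.

### Step 4. Finite blocks

**Lemma 6.2.** *After such a conjugation, there are finite-dimensional subspaces $V_1\subseteq V_2\subseteq\cdots$ with dense union in $H$ such that $V_n$ is invariant under $G$ and $\pi(F_n)$, the algebra $F_n$ acts faithfully on $V_n$, and*
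$$\varphi(b)-\pi(b)\in\operatorname{End}(V_n)\otimes E\qquad(b\in F_n).\tag{4}$$

*Proof.* Start with $F_0=\mathbb C$ and $V_0=0$. Suppose (4) holds for $n$. There are finite rank projections $P$ on $H$ that increase to $1$, have range containing $V_n$, and commute with $G$ and $\pi(F_{n+1})$. Each of them commutes with $\varphi(F_n)$, and $(1-P)\varphi=(1-P)\pi$ on $F_n$. On the unit ball of $F_{n+1}$ the same two statements hold approximately when $P$ is large.

In what follows we integrate over the unitary group of $F_{n+1}$, whose Haar measure is $G$-invariant.

Let $P'$ be the spectral projection of $\int\varphi(u)P\varphi(u)^*\,du$ for $[\frac12,1]$. It is invariant, close to $P$, equal to $P$ modulo $J$, and commutes with $\varphi(F_{n+1})$. Let $w'$ be the unitary part of $PP'+(1-P)(1-P')$. Then $\varphi'=\operatorname{Ad}w'\circ\varphi$ agrees with $\varphi$ on $F_n$, and $\varphi'(F_{n+1})$ commutes with $P$.

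Let $w''$ be the unitary part of $P+(1-P)\int\pi(u)\varphi'(u)^*\,du$. For $b\in F_{n+1}$,
$$w''\varphi'(b)w''^*=P\varphi'(b)+(1-P)\pi(b).$$
So $\operatorname{Ad}(w''w')\circ\varphi$ agrees with $\varphi$ on $F_n$ and satisfies (4) for $n+1$, with $V_{n+1}=PH$.

Both unitaries lie in $1+J^G$ and tend to $1$ as $P$ increases. Choose $P$ so large that $\|w''w'-1\|<2^{-n-2}$, that $F_{n+1}$ acts faithfully on $PH$, and that the spaces $V_n$ have dense union. The product of the successive corrections converges in norm to the required unitary. ∎

By (4), $\varphi$ and $\pi$ compress to unital equivariant homomorphisms $\varphi_n,\pi_n\colon F_n\to\operatorname{End}(V_n)\otimes E^+$. Put
$$B_n=\{(b,f)\in F_n\oplus C([0,1],\operatorname{End}(V_n)\otimes E^+):\ f(0)=\varphi_n(b),\ f(1)=\pi_n(b)\}.$$
The quotient map $q_n\colon B_n\to F_n$ has the equivariant unital completely positive section
$$s_n(b)=\big(b,\ t\mapsto(1-t)\varphi_n(b)+t\pi_n(b)\big).$$

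The scalar functions on $[0,1]$ with equal endpoint values are central in $B_n$. Hence every irreducible representation and every extremal tracial state of $B_n$ factors through $q_n$ or through evaluation at some $t\in(0,1)$.

Write $\bar f$ for the scalar part of $f$, obtained by applying $E^+\to\mathbb C$. Let $B_n^0\subseteq B_n$ be the subalgebra on which $\bar f$ is constant. Extending $f$ by $\pi(b)$ on $V_n^\perp$ identifies the algebras $B_n^0$ with an increasing sequence of unital subalgebras of $B(\varphi)$ with dense union.

### Step 5. The connecting maps

We inductively pass to a subsequence of the pairs $(F_n,V_n)$ and define injective unital equivariant homomorphisms $\Phi_n\colon B_n\to B_{n+1}$.

Suppose $B_n$ has been reached. Choose a finite $G$-invariant set $\mathcal S_n\subseteq B_n$ of positive elements of norm one. By the usual diagonal procedure, we arrange that the images of the sets $\mathcal S_n$ are dense in the positive unit sphere of the limit.

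Since $E^+$ is residually finite-dimensional, there is a finite-dimensional unital representation
$$\nu(b,f)=\bigoplus_l(\mathrm{id}\otimes\nu_l)(f(t_l))$$
with $\|\nu(x)\|>\frac12$ for all $x\in\mathcal S_n$. Sliding the points $t_l$ to $1$ gives a path of representations $\nu^s$, $s\in[0,1]$, such that $\nu^1=\nu$ and $\nu^0$ factors through $q_n$.

Choose the next pair $(F_{n+1},V_{n+1})$ so far out that:

- **(a)** $V_{n+1}\cong V_n\oplus V_n\oplus W$ as covariant representations of $F_n$, where the first summand is $V_n$ itself, and $2\dim V_n\le2^{-n}\dim V_{n+1}$.
- **(b)** Every irreducible representation of $F_{n+1}$ has dimension at least $2^n\dim\nu$, and its restriction to $F_n$ contains $\nu^0$.

Condition (a) can be met because $H$ has infinite multiplicity. Condition (b) can be met because $F$ is simple and infinite-dimensional.

Select one simple summand of $F_{n+1}$ from each $G$-orbit. In that summand, deform the map $q_n\colon B_n\to F_n\subseteq F_{n+1}$ by replacing a copy of $\nu^0$ with $\nu^s$. The orbits are free, so this extends uniquely to a path of unital equivariant homomorphisms $h_s\colon B_n\to F_{n+1}$ with $h_0=q_n$.

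Let $e\in F_{n+1}$ be the invariant projection onto the part that has been deformed. It commutes with every $h_s(B_n)$, and
$$(1-e)h_s(x)=(1-e)q_n(x),\qquad\tau(e)\le2^{-n}\quad\text{for all }\tau\in T(F_{n+1}).\tag{5}$$
Moreover, for $x\in\mathcal S_n$, the element $h_1(x)$ has norm greater than $\frac12$ in every simple summand of $F_{n+1}$.

For $x=(b,f)\in B_n$, use (a) to define
$$f^\sharp(t)=f(t)\oplus\bar f(1-t)\oplus\pi(b)|_W.$$
By (4), this path runs from $\varphi_{n+1}(b)$ to $\pi_{n+1}(b)$. So $\iota_n(x)=(b,f^\sharp)$ defines an equivariant unital homomorphism $\iota_n\colon B_n\to B_{n+1}$.

Now define $\Phi_n(x)=(h_1(x),f')$, where $f'$ is the concatenation of the three paths
$$s\mapsto\varphi_{n+1}(h_{1-s}(x)),\qquad f^\sharp,\qquad s\mapsto\pi_{n+1}(h_s(x)).$$
This homomorphism is unital, equivariant and injective. Shrinking the two outer paths gives an equivariant homotopy from $\Phi_n$ to $\iota_n$.

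Let $A_\infty=\varinjlim(B_n,\Phi_n)$. It is unital, separable and nuclear.

### Step 6. Properties of the limit

**Simplicity.** Let $\beta$ be an irreducible representation of $B_{n+1}$. Then $\beta\circ\Phi_n$ has a nonzero subrepresentation that factors through $q_n$. Indeed, if $\beta$ lies over the middle path, use the summand $W$. In all other cases use (5) and the fact that $1-e$ is full in $F_{n+1}$.

Apply this one stage later, and recall that $q_{n+1}\Phi_n=h_1$. It follows that every $x\in\mathcal S_n$ has norm greater than $\frac12$ in every irreducible representation of $B_{n+2}$, and so in every nonzero quotient of $A_\infty$. By the density of the sets $\mathcal S_n$, the algebra $A_\infty$ is simple.

**The $KK^G$-class.** Both $B_n^0$ and $B_n$ contain the ideal $S(\operatorname{End}(V_n)\otimes E)$. The first quotient is $F_n$. The second is an extension of $F_n$ by $S\operatorname{End}(V_n)$, split by the first. Hence the inclusions give a $KK^G$-equivalence
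$$B_n^0\oplus S\operatorname{End}(V_n)\cong B_n.$$
On $B_n^0$, the map $\iota_n$ is the inclusion into $B_{n+1}^0$. On $S\operatorname{End}(V_n)$, it sends a loop to the direct sum of that loop and its reverse, so its class is zero.

Thus the inclusions $B_n^0\to B_n$ form a morphism of inductive systems in $KK^G$. By (F3), it extends to a morphism of the homotopy colimit triangles. This gives a class $\kappa_1\colon B(\varphi)\to A_\infty$ that restricts to the class of $B_n^0\to B_n\to A_\infty$ for each $n$.

For any $G$-algebra $Z$, the maps $KK^G_*(B_n,Z)\to KK^G_*(B_n^0,Z)$ are onto, and their kernels form a tower with zero connecting maps. So they induce isomorphisms on $\varprojlim$ and $\varprojlim^1$. By the Milnor sequences, $\kappa_1$ is invertible. It preserves the class of the unit, and by (3) so does $\kappa=\kappa_1\circ\kappa_0$.

**Traces.** We claim that
$$\big|\tau\big(\Phi_n(x)-s_{n+1}(q_n(x))\big)\big|\le6\cdot2^{-n}\|x\|\qquad\text{for }x\in B_n,\ \tau\in T(B_{n+1}).\tag{6}$$
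We may assume that $\tau$ is extremal and $\|x\|\le1$. If $\tau$ factors through $q_{n+1}$, the claim follows from (5).

Otherwise $\tau$ comes from a tracial state of a fibre $\operatorname{End}(V_{n+1})\otimes E^+$. In this fibre, the projections $\varphi_{n+1}(e)$ and $\pi_{n+1}(e)$ and the projection onto $V_n\oplus V_n$ each have trace at most $2^{-n}$. Put $b=q_n(x)$. By (4) and (5), the value of $\Phi_n(x)$ differs from $\pi_{n+1}(b)$ by at most two terms, each of norm at most $2$ and each supported under one of these projections. The value of $s_{n+1}(b)$ differs from $\pi_{n+1}(b)$ by one such term. This proves (6).

Checking on extremal traces shows that $\tau\circ s_n$ is tracial for every $\tau\in T(B_n)$. So we have equivariant unital positive maps
$$\operatorname{Aff}T(F_n)\xrightarrow{\ s_n\ }\operatorname{Aff}T(B_n)\xrightarrow{\ q_n\ }\operatorname{Aff}T(F_{n+1}).$$
By $q_ns_n=\mathrm{id}$ and (6), they form an approximate intertwining with errors summable in norm. They therefore induce an equivariant isomorphism of order unit spaces $\operatorname{Aff}T(A_\infty)\cong\operatorname{Aff}T(F)$. Hence $T(A_\infty)\cong\Delta$.

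This isomorphism sends the function defined by a self-adjoint $x\in B_n$ to the limit, as $m\to\infty$, of the functions defined by $q_m\Phi_{m-1}\cdots\Phi_n(x)$. The map $q_{m+1}\Phi_m$ is homotopic to $q_m$, so this sequence is constant when $x$ is a projection over $B_n$. Therefore $\rho_{A_\infty}\circ(\kappa_1)_*=\rho_F\circ q_*$. By (3),
$$\rho_{A_\infty}\circ\kappa_*=\rho_F\circ j_*=\rho.$$

**Conclusion.** Put $A=A_\infty\otimes\mathcal Z$, with the trivial action on $\mathcal Z$. This changes neither the $KK^G$-class with its unit, nor the traces, nor the pairing. The algebra $A$ is $KK$-equivalent to $X$, so it satisfies the UCT and is classifiable.

It remains to prove strong outerness. Choose central projections $p_{n,h}\in F_n$, for $h\in G$, with sum $1$ and $gp_{n,h}=p_{n,gh}$. Put $y_{n,h}=s_n(p_{n,h})\in A$, and fix $\tau\in T(A)$. By (6), every contraction $x\in\ker q_n$ satisfies $\tau(x^*x)\le6\cdot2^{-n}$. So, in the $2$-norm of $\tau$, the sequences $(y_{n,h})_n$ are asymptotically central and asymptotically orthogonal for distinct $h$.

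If some $g\ne1$ were inner in the GNS closure, we would have $\|y_{n,gh}-y_{n,h}\|_2\to0$. Then $\|y_{n,h}^2\|_2\to0$ for every $h$. This contradicts $\sum_hy_{n,h}=1$. ∎

## 7. Proof of Theorem B

(1) If $\alpha$ is a lift to $A$, then $\alpha\otimes\mathrm{id}$ is a lift to $A\otimes\mathcal O_\infty$.

Conversely, suppose the action on $K$-theory lifts to $X=A\otimes\mathcal O_\infty$. If $T(A)$ is empty, put $A'=X$. Otherwise, let $A'$ be given by Theorem C with $\Delta=T(A)$ and $\rho=\rho_A$. In both cases $A'$ is a classifiable $G$-algebra, and $\mathrm{Ell}(A')\cong\mathrm{Ell}(A)$ equivariantly. Lift this isomorphism by (F1), and transport the action to $A$.

(2) The statement for classifiable algebras follows from (1) and (F2). It covers infinite-dimensional simple unital AF algebras, whose tracial states are the states of $K_0$. For algebras of compact operators there is nothing to prove.

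Now let $A$ be a nonunital, nonelementary simple AF algebra, with dimension group $D$ and scale $\Sigma$. Choose an invariant element $u>0$ of $D$. Lift the action to the unital AF algebra $A_u$ with invariant $(D,u)$. The map $x\mapsto\hat x$ from $D$ to $\operatorname{Aff}T(A_u)$ has dense range, and $x>0$ if and only if $\hat x$ is strictly positive.

Take a cofinal sequence $0<d_1<d_2<\cdots$ in $\Sigma$, and let $f_n$ be the $G$-average of $\hat d_n$. Since $\Sigma$ is invariant, $\sup_nf_n=\sup_n\hat d_n$. Choose $x_n\in D$ with $f_n<|G|\hat x_n<f_{n+1}$. Put $x_0=0$ and $y_n=\sum_ggx_n$. Then $(x_n)$ is increasing and $f_n<\hat y_n<f_{n+1}$ for $n\geq1$. By compactness of $T(A_u)$, the sequence $(y_n)$ lies in $\Sigma$ and is cofinal there.

Let $r_n\in A_u\otimes\mathcal K$ be a projection of class $x_n-x_{n-1}$. Then $\operatorname{diag}_g(gr_n)$ is an invariant projection of class $y_n-y_{n-1}$ in $\operatorname{End}(\ell^2G)\otimes A_u\otimes\mathcal K$. Place these projections orthogonally, using $\mathcal K\cong\mathcal K\otimes\mathcal K$.

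They generate an invariant hereditary subalgebra. This is an AF algebra with scaled dimension group $(D,\Sigma)$, on which $G$ induces the given action. Elliott's classification of AF algebras transports the action to $A$. ∎
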